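\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage{hyperref}

\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lemm}[theo]{Lemma}
\newtheorem{coro}[theo]{Corollary}
\theoremstyle{definition}
\newtheorem{exem}[theo]{Example}
\newtheorem{prob}{Problem}
\numberwithin{equation}{section}

\newcommand{\RR}{\mathbb R}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\HH}{\mathbb H}
\newcommand{\HxR}{\mathbb H^2\times\mathbb R}
\newcommand{\Sol}{\mathrm{Sol}_3}
\newcommand{\Nil}{\mathrm{Nil}_3}
\newcommand{\calP}{\mathcal P}
\newcommand{\calQ}{\mathcal Q}
\newcommand{\calA}{\mathcal A}
\newcommand{\eps}{\varepsilon}
\newcommand{\del}{\partial}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Per}{Per}
\DeclareMathOperator{\Vol}{Vol}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\Hess}{Hess}

\title[Stable constant mean curvature surfaces in $\Sol$]{On the existence of
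stable constant mean curvature surfaces in $\Sol$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that $\Sol$, with any left invariant metric, contains properly
embedded, triply periodic, stable surfaces of constant mean curvature $H$ for
every small $H>0$. The critical mean curvature of this space is zero, so this
disproves the Stability Conjecture of Meeks, Mira, P\'erez and Ros. We also show
that the conjecture fails in the non-unimodular groups close to $\Sol$.
\end{abstract}

\maketitle

\section{Introduction}

A homogeneous three-manifold $X$ diffeomorphic to $\RR^3$ has a \emph{critical
mean curvature} $H(X)$, defined as the infimum of $\max_\Sigma|H|$ over all
closed immersed surfaces $\Sigma$. It equals half of the Cheeger constant of
$X$ \cite{MMPR}, and is $0$ for $\RR^3$, $\Nil$ and $\Sol$, $1/2$ for $\HxR$
and $1$ for $\HH^3$. Planes in $\RR^3$ and horospheres in $\HH^3$ are complete
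stable surfaces of critical mean curvature, and in these two spaces no complete
stable surface has larger constant mean curvature. The Stability Conjecture of
Meeks, Mira, P\'erez and Ros, stated in the last section of \cite{MP}, asserts
that this is a general phenomenon: for every Lie group $X$ diffeomorphic to
$\RR^3$, with a left invariant metric,
\begin{equation}\label{eq:conj}
H(X)=\sup\{H : X \text{ contains a complete stable $H$-surface}\}.
\end{equation}
Here an $H$-surface is a two-sided immersed surface of constant mean curvature
$H$, and stability means that the Jacobi operator is nonnegative on all
compactly supported functions.

The earlier results that we know of are upper bounds for this supremum.
Rosenberg \cite{Rosenberg} proved that there is no complete stable $H$-surface
when $3H^2+\frac12\mathrm{Scal}>0$. This is sharp in $\RR^3$ and $\HH^3$. In
$\HxR$, where it was obtained by Nelli and Rosenberg \cite{NR}, and in the
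standard $\Sol$, it gives only $H\le1/\sqrt3$. In the spaces with
four-dimensional isometry group, the conjectured bound holds for parabolic
surfaces \cite{MPR}; see also the recent paper \cite{Manzano}. In $\Sol$, the
conjecture predicts that every complete stable $H$-surface is minimal.

We show here that this prediction is false, for every left invariant metric and
even among properly embedded surfaces of bounded curvature. Our main result,
Theorem~\ref{theo:main}, states that every compact quotient of $\Sol$ by a
lattice has a finite cover which contains a closed embedded stable $H$-surface
for each sufficiently small $H>0$. The lifts of these surfaces are stable and
triply periodic. A deformation argument then gives
Theorem~\ref{theo:nonunimodular}: the conjecture also fails in the
non-unimodular groups near $\Sol$, where the critical mean curvature is
positive.

The proof combines two ideas from the work of Kloeckner and Mazzeo \cite{KM} on
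minimal surfaces in $\HxR$. They construct periodic surfaces by minimizing area
in a compact quotient, after twisting the group of periods by vertical
translations, so that the height oscillates with linear growth. They also fill
their butterfly curves using a composite barrier, in which the boundary of one
piece is hidden behind other pieces. In $\Sol$, vertical translations act
hyperbolically on the horizontal ones, and the twisting therefore removes all
the Killing fields from the quotient. Proposition~\ref{prop:periods} shows that
a periodic counterexample must be twisted in this way. To produce one, we
assemble a periodic surface from saddles over rectangles, enclose it between
two composite barriers, and minimize between these. All the pieces of the
barriers are level sets of explicit functions, and their mean curvature is
governed by a single identity, Proposition~\ref{prop:identity}.

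Our saddles are explicit approximations to the Scherk-type minimal graphs of
$\Sol$, for which we refer to \cite{Nguyen,Menezes}. The way in which they are
stacked is modelled on classical constructions of surfaces in torus bundles and
in Anosov flows \cite{FH,Fried}, though we use no result from those papers.

\section{The geometry of $\Sol$}

We begin by fixing coordinates, and then introduce the class of functions
from which everything else is built.

\subsection{Notation}\label{sec:notation}

The group $\Sol$ is $\RR^3$ with the product
\[
(x,y,z)\cdot(x',y',z')=(x+e^{-z}x',\,y+e^zy',\,z+z').
\]
The fields $E_1=e^{-z}\del_x$, $E_2=e^z\del_y$ and $E_3=\del_z$ are left
invariant and preserve the volume form $dx\,dy\,dz$. For $|\kappa|<1$ and
$\eps>0$, let $X_{\kappa,\eps}$ be $\Sol$ with the left invariant metric for
which
\begin{equation}\label{eq:metric}
|\nabla F|^2=\eps\big((E_1F)^2+2\kappa\,E_1F\,E_2F+(E_2F)^2\big)+(E_3F)^2 .
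\end{equation}
Up to an automorphism and a constant factor, every left invariant metric is that
of some $X_{\kappa,1}$: take $E_3$ orthogonal to the derived algebra, and take
for $E_1,E_2$ suitably normalized eigenvectors of its adjoint action. The
standard metric has $\kappa=0$. We fix $\kappa$ from now on, and set
\[
\vartheta=1-|\kappa|.
\]

The automorphism $\delta_\ell(x,y,z)=(\ell x,\ell y,z)$ is an isometry from
$X_{\kappa,\ell^{-2}}$ to $X_{\kappa,1}$, so making $\eps$ small amounts to
dilating the horizontal directions. The map $(x,y,z)\mapsto(y,x,-z)$ is an
isometry, and $x\mapsto-x$ only changes the sign of $\kappa$.

We call the elements of the subgroup $\{z=0\}$ \emph{horizontal translations}.
Any other element is conjugate by a horizontal translation to some
$(0,0,\tau)$, which acts by $(x,y,z)\mapsto(e^{-\tau}x,e^\tau y,z+\tau)$. If
$\Lambda$ is a lattice in $\Sol$, its horizontal translations form a lattice
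$L\subset\RR^2$ and $\Lambda/L$ is infinite cyclic \cite{Scott}. Since $L$ is
discrete and invariant under some $\mathrm{diag}(e^{-\tau},e^\tau)$ with
$\tau\ne0$, it contains no nonzero vector on the coordinate axes.

An $H$-surface $\Sigma$ with unit normal $\nu$ is \emph{stable} if
\[
\int_\Sigma|\nabla\zeta|^2-\big(|\mathrm{II}|^2+\Ric(\nu,\nu)\big)\zeta^2\ge0
\qquad\text{for all }\zeta\in C^\infty_c(\Sigma).
\]
No volume constraint is imposed on $\zeta$. If $\Sigma$ is closed and stable,
the first eigenfunction of the Jacobi operator lifts to a positive
supersolution on any covering of $\Sigma$, so all these coverings are stable
as well \cite{FCS}.

\subsection{Scherk functions}

We say that $F$ is a \emph{Scherk function} on an open set if locally
\[
F=e^zf(x)+e^{-z}g(y),
\]
where $f$ and $g$ are of class $C^{1,1}$, $|f'|\le1$, $|g'|\le1$, and almost
everywhere
\begin{equation}\label{eq:scherk}
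f'^2=1+2ff'',\qquad g'^2=1+2gg''.
\end{equation}
With such a function we associate
\[
u=e^{-z}f'',\qquad v=e^zg''.
\]
Equation \eqref{eq:scherk} is satisfied by affine functions of slope $\pm1$
and by parabolas with slopes $\pm1$ at their roots. For an interval
$I=[t_1,t_2]$, we define
\[
\varphi_I(t)=\frac{(t-t_1)(t_2-t)}{t_2-t_1}\quad\text{if }t\in I,\qquad
\varphi_I(t)=-\dist(t,I)\quad\text{if }t\notin I .
\]
Both $\varphi_I$ and $-\varphi_I$ are $C^{1,1}$, $1$-Lipschitz solutions of
\eqref{eq:scherk}.

\begin{prop}\label{prop:identity}
If $F$ is a Scherk function on an open subset of $X_{\kappa,\eps}$, then almost
everywhere
\begin{equation}\label{eq:identity}
\begin{split}
|\nabla F|^2\Delta F-\Hess F(\nabla F,\nabla F)
={}&\eps\big(2(1+\kappa f'g')F+(u+v)F^2\big)\\
&+\eps^2(1-\kappa^2)(g'^2u+f'^2v).
\end{split}
\end{equation}
\end{prop}

Where $\nabla F\neq0$, the left side equals
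$|\nabla F|^3\dv(\nabla F/|\nabla F|)$.

\begin{proof}
Write $F_1=e^zf$ and $F_2=e^{-z}g$, so that $E_1F=f'$, $E_2F=g'$ and
$F_z=F_1-F_2$. We have $E_1f'=u$, $E_2g'=v$, $E_1F_z=f'$, $E_2F_z=-g'$ and
$F_{zz}=F$. Set $p_1=f'+\kappa g'$, $p_2=g'+\kappa f'$ and $n=p_1f'+p_2g'$.
Then $\nabla F=\eps(p_1E_1+p_2E_2)+F_zE_3$, and
\begin{gather*}
|\nabla F|^2=\eps n+F_z^2,\qquad \Delta F=\eps(u+v)+F,\\
\Hess F(\nabla F,\nabla F)=\eps^2(p_1^2u+p_2^2v)+\eps F_z(f'^2-g'^2)+F_z^2F .
\end{gather*}
The terms of order zero in $\eps$ cancel. The coefficient of $\eps^2$ is
$(n-p_1^2)u+(n-p_2^2)v$, which is as stated. The coefficient of $\eps$ is
\[
nF-F_z(f'^2-g'^2)+F_z^2(u+v)=2F_2f'^2+2F_1g'^2+2\kappa f'g'F+F_z^2(u+v).
\]
By \eqref{eq:scherk}, $f'^2=1+2F_1u$ and $g'^2=1+2F_2v$. The result follows
since $F_z^2+4F_1F_2=F^2$.
\end{proof}

\begin{coro}\label{coro:criterion}
Given $t>0$ and $C_1>0$, there is $\eps_0>0$ such that for each
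$\eps\le\eps_0$ there is $h_0>0$ with the following property. If a Scherk
function satisfies, almost everywhere on an open set,
\begin{equation}\label{eq:criterion}
F\ge t,\qquad (u+v)F\ge-\vartheta,\qquad |u|+|v|+|F_z|\le C_1,
\end{equation}
then on this set $\nabla F\ne0$, and $\dv(\nabla F/|\nabla F|)\ge h_0$ almost
everywhere, with respect to the metric of $X_{\kappa,\eps}$.
\end{coro}

\begin{proof}
The right side of \eqref{eq:identity} is at least
$\eps\vartheta t-\eps^2C_1\ge\eps\vartheta t/2$ when $\eps$ is small. The left
side is locally bounded by a multiple of $|\nabla F|^2$, so $\nabla F$ cannot
vanish. Finally, $|\nabla F|^2\le4\eps+C_1^2$.
\end{proof}

\subsection{Examples}\label{sec:examples}

The following zero sets of Scherk functions are the pieces of the surface
constructed in Section~\ref{sec:model}.

\begin{exem}
The function $e^zx+e^{-z}y$ has $u=v=0$, so its zero set is minimal. This
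surface is swept out by a horizontal line under the translations $(0,0,\tau)$,
much like the example in \cite{KM} which is invariant under a diagonal
translation of $\HxR$. By \eqref{eq:identity}, the slabs
$\{|e^zx+e^{-z}y|\le t\}$ around it are strictly mean convex.
\end{exem}

\begin{exem}
The \emph{saddle} over a closed rectangle $R=I\times J$ is
\[
\Gamma_R=\{(x,y,z): (x,y)\in R,\ e^z\varphi_I(x)-e^{-z}\varphi_J(y)=0\}.
\]
It consists of the vertical lines over the four corners and of the graph
$e^{2z}=\varphi_J(y)/\varphi_I(x)$ over the interior of $R$. This graph tends
to $+\infty$ along the sides parallel to the $y$-axis and to $-\infty$ along
the other two.
\end{exem}

\begin{exem}\label{ex:corner}
Suppose that $R=I\times J$ and $R'=I'\times J'$ have a common corner and lie in
opposite quadrants there. Let $f$ equal $\varphi_I$ on $I$ and $-\varphi_{I'}$
on $I'$, and let $g$ equal $-\varphi_J$ on $J$ and $\varphi_{J'}$ on $J'$. The
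slopes match at the corner, so $e^zf+e^{-z}g$ is a Scherk function near the
vertical line over this corner, with nonzero gradient. Its zero set there is
$\Gamma_R\cup\Gamma_{R'}$.
\end{exem}

\section{Stable surfaces in compact quotients}

This section contains the existence principle that we use, and a restriction on
the surfaces which it can produce.

\subsection{Composite barriers}

A closed subset $B$ of a Riemannian three-manifold is an \emph{$h_0$-barrier}
if for each $p\in\del B$ there is a $C^{1,1}$ function $G$, defined near $p$,
such that
\[
\nabla G\ne0,\qquad \{G\ge G(p)\}\subset B,\qquad
\dv\frac{\nabla G}{|\nabla G|}\ge h_0\quad\text{a.e.}
\]
The function $G$ may change from point to point, so $B$ can be a union of
overlapping pieces. The next result is standard in spirit, and we include the
proof because our barriers are not smooth.

\begin{prop}\label{prop:barriers}
Let $M$ be a closed connected Riemannian three-manifold containing two disjoint
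$h_0$-barriers $B_+$ and $B_-$ with nonempty interiors. Then for each
$H\in(0,h_0/2)$, $M$ contains a closed embedded stable $H$-surface.
\end{prop}

\begin{proof}
Set $h=2H$, and let $\Omega$ minimize
$\calA(\Omega)=\Per(\Omega)-h\Vol(\Omega)$ among sets of finite perimeter which
contain $B_-$ and are disjoint from $B_+$, up to null sets. We claim that
$\Omega$ has measure zero near each $p\in\del B_+$.

Let $G$ be as in the definition, with $G(p)=0$, and let $O$ be a small ball
around $p$, disjoint from $B_-$. Put $\tilde G=G-\mu\dist(p,\cdot)^2$ and
$\nu=\nabla\tilde G/|\nabla\tilde G|$. For small $\mu>0$, we have
$\dv\nu\ge h'>h$ almost everywhere in $O$. For small $r>0$, the points near
$\del O$ at which $\tilde G>-r$ lie in $B_+$. Hence
$Z=\Omega\cap O\cap\{\tilde G>-r\}$ is, up to a null set, relatively compact
in $O$. For almost every such $r$, the divergence theorem gives
\[
h'\Vol(Z)\le\int_Z\dv\nu\le\Per(\Omega)-\Per(\Omega\setminus Z),
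\]
because the outer normal of $Z$ along $\{\tilde G=-r\}$ is $-\nu$. Thus
$\calA(\Omega\setminus Z)\le\calA(\Omega)-(h'-h)\Vol(Z)$, and so
$\Vol(Z)=0$. This proves the claim. The same argument applies to
$M\setminus\Omega$ near $\del B_-$, where the volume term has the favorable
sign.

The boundary of $\Omega$ therefore stays away from both obstacles, and $\Omega$
is an unconstrained local minimizer of $\calA$. By the regularity theory for
such minimizers in dimension three, see \cite{Morgan,ZZ}, $\del\Omega$ is a
smooth closed embedded surface. It is nonempty since $\Omega$ and its
complement both have positive volume. The first and second variations of
$\calA$ show that it is a stable $H$-surface.
\end{proof}

\subsection{The periods of a stable surface}

In a flat torus, translations give Jacobi functions which change sign on every
closed $H$-surface with $H\neq0$. Similar arguments apply in $\Sol$ unless the
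surface has as many periods as possible.

\begin{prop}\label{prop:periods}
Let $\Lambda$ be a lattice, and let $\Sigma$ be a closed, connected, embedded,
stable $H$-surface in $\Lambda\backslash X_{\kappa,\eps}$, with $H\ne0$. Then
the image $\Lambda_\Sigma$ of $\pi_1(\Sigma)$ has finite index in $\Lambda$.
\end{prop}

\begin{proof}
We regard $\Sigma$ as a closed embedded surface in
$\Lambda_\Sigma\backslash X_{\kappa,\eps}$.

Suppose first that $\Lambda_\Sigma$ consists of horizontal translations. Then
the function $z$ and the Killing fields $\del_x,\del_y$ are defined on this
quotient. The normal components of these fields are Jacobi functions which
vanish where $z$ is maximal on $\Sigma$. On a closed stable surface, a nonzero
Jacobi function is a first eigenfunction and has no zeros. Hence both vanish
identically, and $\Sigma$ is horizontal. But horizontal planes are minimal.

So $\Lambda_\Sigma$ contains an element which is not horizontal. Its subgroup
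of horizontal translations is then invariant under a hyperbolic matrix, and
has rank $0$ or $2$. Rank $2$ is the desired conclusion. If the rank is $0$, we
may assume that $\Lambda_\Sigma$ is generated by some $(0,0,\tau)$. The
quotient is an open solid torus, on which the dilations $\delta_\ell$ act, and
$\Sigma$ bounds a compact region. The volume enclosed by
$\delta_{\sqrt t}(\Sigma)$ is linear in $t$, while its area is
\[
\int_\Sigma\sqrt{t^2\nu_3^2+t(1-\nu_3^2)},\qquad \nu_3=\langle\nu,E_3\rangle .
\]
This has strictly negative second derivative in $t$, since $\Sigma$ is not
horizontal. This contradicts stability.
\end{proof}

\section{A periodic surface made of saddles}\label{sec:model}

Fix a lattice $\Lambda_0\subset\Sol$. We now construct a properly embedded
surface $S$ which is invariant under a finite index subgroup of $\Lambda_0$,
and which is the zero set of a Scherk function except along a discrete family
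of vertical lines. The metric plays no role in this section.

\subsection{A family of rectangles}

After conjugating by a horizontal translation, we may assume that $\Lambda_0$
contains $(0,0,\tau)$ for some $\tau>0$. The matrix
$A=\mathrm{diag}(e^{-\tau},e^\tau)$ preserves the lattice $L_0$ of horizontal
translations in $\Lambda_0$. Replacing $\tau$ by a multiple, we arrange that
$A$ acts trivially on $L_0/4L_0$. Its trace is then $4k+2$ for an integer
$k\ge1$.

Choose $e_0\in L_0$ with positive coordinates, and define $e_j\in L_0$,
$j\in\ZZ$, by $e_1=(Ae_0-e_0)/2$ and $e_{j+2}=Ae_j$. Then
\[
e_j=((-1)^ja_j,b_j)\ \text{ with }a_j,b_j>0,\qquad
e_{j+1}=e_{j-1}+2k_je_j,
\]
where $k_j=1$ for odd $j$ and $k_j=k$ for even $j$. In particular
$a_j>2a_{j+1}$ and $b_{j+1}>2b_j$. The sets
\[
\calP=\{me_j+ne_{j+1}: m+n\text{ even}\},\qquad
\calQ=\{me_j+ne_{j+1}: m+n\text{ odd}\}
\]
do not depend on $j$, by the recursion, and so they are invariant under $A$.
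Let $\Lambda_1$ be the finite index subgroup of $\Lambda_0$ generated by
$\calP$ and $(0,0,\tau)$.

Consider the two families of disjoint segments
\[
V_j=\calP+\big(\{0\}\times[-b_j,b_j]\big),\qquad
U_j=\calQ+\big([-a_j,a_j]\times\{0\}\big).
\]
Note that $V_j$ increases with $j$ and $U_j$ decreases. Together they form a
system of staircases in the plane, and the passage from the $j$th system to the
next takes place across the rectangle
\[
R_j=\big((-1)^j[0,a_j-a_{j+1}]\big)\times[b_j,b_{j+1}]
\]
and its translates by $\calP$. We call these the \emph{rectangles of
generation $j$}. Since $R_j=e_j+e_{j+1}-R_j$, this family is also invariant
under $-\mathrm{Id}$.

\begin{lemm}\label{lemm:segments}
The rectangle $R_j$ meets exactly two segments of $V_{j+1}$, those centered at
$0$ and $e_j+e_{j+1}$, and it meets them along its sides parallel to the
$y$-axis. It meets exactly two segments of $U_j$, those centered at $e_j$ and
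$e_{j+1}$, and it meets them along its other two sides. It is disjoint from
$V_{j-1}$ and from $U_{j+2}$.
\end{lemm}

\begin{proof}
Reflecting in $x$ if necessary, assume that $j$ is even. Write $a>a'$ for
$a_j,a_{j+1}$ and $b<b'$ for $b_j,b_{j+1}$, so that
$me_j+ne_{j+1}=(ma-na',mb+nb')$.

A segment of $V_{j+1}$ with this center meets $R_j$ if and only if
\[
0\le ma-na'\le a-a',\qquad b-b'\le mb+nb'\le2b'.
\]
If $m\ge1$, the first condition gives $n\ge1$, the second then gives $n=1$, and
the first gives $m=1$. If $m\le0$, the first gives $n\le0$, the second gives
$n=0$, and the first gives $m=0$.

A segment of $U_j$ with this center meets $R_j$ if and only if
\[
b\le mb+nb'\le b',\qquad -a\le ma-na'\le2a-a'.
\]
If $n\ge1$, the first condition gives $m\le0$, the second gives $m=0$, and the
first gives $n=1$. If $n\le0$, the first gives $m\ge1$, the second gives $m=1$,
and the first gives $n=0$.

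Measured from the centers of these four segments, the sides of $R_j$ occupy the
intervals $\pm[b,b']$ and $\pm[a',a]$. The remaining assertions follow.
\end{proof}

We say that $R_j$ is \emph{attached} to these four centers, and extend this
terminology by translation. The rectangles attached to $w\in\calP$ are the
$w\pm R_j$, and those attached to $w\in\calQ$ are the $w\pm(R_j-e_j)$. In
either case, they have sides which tile a line through $w$ with the point $w$
removed. Along each of the two half-lines, they lie alternately on one side and
on the other.

\begin{lemm}\label{lemm:rectangles}
The rectangles have the following properties.
\begin{enumerate}
\item No rectangle contains a point of $\calP\cup\calQ$.
\item A corner of a rectangle belongs to exactly one other rectangle. It is a
corner of that one too, and the two lie in opposite quadrants.
\item The saddles over two distinct rectangles can only meet along the vertical
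line over a common corner.
\end{enumerate}
\end{lemm}

\begin{proof}
The first statement holds because $\calP\subset V_{j-1}$ and
$\calQ\subset U_{j+2}$ for all $j$.

For the second, we may assume that the corner is $(0,b_j)$, which lies in
$V_j\cap U_j$. By Lemma~\ref{lemm:segments}, a rectangle containing it has
generation $i\in\{j-1,j\}$. It meets the segment of $V_{i+1}$ centered at $0$,
so it is attached to $0$. Hence it is $R_{j-1}$ or $R_j$.

For the third, it now suffices to consider rectangles $R=I\times J$ and
$R'=I'\times J'$, of generations $i\le j$, whose interiors meet. The sides of
$R'$ parallel to the $x$-axis lie in $U_j\subset U_i$, so they miss the
interior of $R$, and this forces $J\subset J'$. The sides of $R$ parallel to
the $y$-axis lie in $V_{i+1}\subset V_{j+1}$, and likewise $I'\subset I$. If
$i=j$ the rectangles coincide. If $i<j$ both inclusions are strict. Inside an
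interval $[t_1,t_2]$ we have
$1/\varphi_{[t_1,t_2]}(t)=1/(t-t_1)+1/(t_2-t)$, so
$\varphi_J/\varphi_I<\varphi_{J'}/\varphi_{I'}$ on the common interior. Thus
the graph over $R'$ lies strictly above the graph over $R$.
\end{proof}

\subsection{The surface near its axes}\label{sec:axes}

We call the vertical lines over the points of $\calP\cup\calQ$ the
\emph{axes}, and let $S$ be the union of the axes and of the saddles over all
the rectangles. This set is invariant under $\Lambda_1$.

The saddles accumulate only at the axes. Indeed, if $(x,y,z)\in\Gamma_R$ with
$|z|\le Z$ and $R=I\times J$ of generation $j$, then
\[
\dist(x,\del I)\le2\varphi_I(x)=2e^{-2z}\varphi_J(y)\le e^{2Z}b_{j+1}.
\]
Hence $(x,y)$ is within distance $(1+e^{2Z})b_{j+1}$ of a point of $\calP$ to
which $R$ is attached, and this tends to $0$ as $j\to-\infty$. The same holds
with $\calQ$ in place of $\calP$ as $j\to+\infty$. Each generation is locally
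finite, so $S$ is closed. By Lemma~\ref{lemm:rectangles}, near any point which
is not on an axis, $S$ is either a single saddle or a pair of saddles as in
Example~\ref{ex:corner}. In both cases Section~\ref{sec:examples} provides a
local defining function, determined up to sign, which is a Scherk function with
nonzero gradient.

To describe $S$ near an axis, we translate this axis to $\{x=y=0\}$. If it lies
over $\calQ$, we also apply $(x,y,z)\mapsto(y,x,-z)$. Set
\[
\xi=e^zx,\qquad \eta=e^{-z}y,\qquad N(r)=\{|\xi|\le r,\ |\eta|\le r\}.
\]
The \emph{tube} $N(r)$ is invariant under $(0,0,\pm\tau)$, which generate the
stabilizer of the axis, and it is compact modulo this group. The previous
paragraph and Lemma~\ref{lemm:rectangles}(1) therefore give a $\delta>0$ such
that the tubes $N(2\delta)$ around distinct axes are disjoint, and each meets
only the saddles attached to its own axis.

The sides of the attached rectangles divide the $y$-axis, with the origin
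removed, into closed intervals. These are the $\pm[b_j,b_{j+1}]$ or the
$\pm[a_{j+1},a_j]$, and we call them \emph{basic}. If $I$ is a basic interval,
of length $|I|$, and $d_I$ is the width of the corresponding rectangle, then
\begin{equation}\label{eq:basic}
\tfrac12|y|\le|I|\le C|y|\ \text{ for }y\in I,\qquad C^{-1}\le d_I|I|\le C .
\end{equation}
Here and below, $C$ depends only on the sequence $(e_j)$. We call $I$
\emph{positive} if its rectangle lies in $\{x\le0\}$ and \emph{negative}
otherwise. Adjacent basic intervals have opposite signs. Define $g=\varphi_I$
on each positive interval, $g=-\varphi_I$ on each negative interval, and
$g(0)=0$. This function is $1$-Lipschitz, it is a $C^{1,1}$ solution of
\eqref{eq:scherk} locally away from $0$, and
\begin{equation}\label{eq:beta}
|g(y)|\le(1-\beta)|y|
\end{equation}
for a constant $\beta>0$ depending only on $(e_j)$.

Let $m_+(y)$ equal $1/d_I$ on each negative interval $I$ and on the adjacent
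quarters of its two neighbors. Extend it affinely across the middle halves of
the positive intervals, and set $m_+(0)=0$. Define $m_-$ in the same way, with
the two signs exchanged. By \eqref{eq:basic}, $m_\pm(y)\le C|y|$. In the tube
$N(2\delta)$ we set
\begin{equation}\label{eq:tube}
F=e^zf(x,y)+e^{-z}g(y),\qquad
f(x,y)=\begin{cases}x-m_+(y)x^2,&x\ge0,\\ x+m_-(y)x^2,&x\le0.\end{cases}
\end{equation}
Since $|x|m_\pm(y)\le C|\xi||\eta|$, we can decrease $\delta$ so that
$\frac12\le\del_xf\le1$ in this tube, and so that $F$ has the sign of $\xi$ on
the faces $\xi=\pm2\delta$. Note also that
\begin{equation}\label{eq:error}
|F-\xi-e^{-z}g(y)|\le C\xi^2|\eta| .
\end{equation}

The zero set of $F$ is exactly $S\cap N(2\delta)$, which is thus a Lipschitz
graph in the $x$ direction. Call a point of the tube \emph{exceptional} if
$y=0$, or if $x\ge0$ and $y$ lies in the closed middle half of a positive
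interval, or if $x\le0$ and $y$ lies in the closed middle half of a negative
interval. Near any other point, $f$ does not depend on $y$ and $F$ is a Scherk
function. The points of $S$ off the axis are not exceptional, and near them $F$
agrees up to sign with the local defining function found above.

\subsection{A global defining function}

We have shown that $S$ is a properly embedded Lipschitz surface in $\RR^3$.
Counting crossings modulo $2$, we can assign signs to the components of its
complement so that the two sides of $S$ have opposite signs at each point. Let
$\Lambda\subset\Lambda_1$ be the subgroup, of index at most $2$, which preserves
these signs. We give each local defining function the sign of the components.
For the tubes, we do this by replacing $x$ by $-x$ if necessary, which changes
the sign of \eqref{eq:tube}.

Now glue these functions by a partition of unity on $\Lambda\backslash\Sol$.
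We use the open tubes of size $2\delta$, small neighborhoods of the remaining
points of $S$ which avoid the tubes $N(\delta)$, and the complement of $S$ and
of the tubes $N(\delta)$, on which we take the constants $\pm1$. Along $S$, the
functions being glued have the same germ. This gives the following result.

\begin{prop}\label{prop:defining}
There is a continuous $\Lambda$-invariant function $F$ on $\Sol$ which vanishes
exactly on $S$, is a Scherk function near every point of $S$ not on an axis,
and is given by \eqref{eq:tube} in the tube $N(\delta)$ around each axis.
\end{prop}

\section{Stable surfaces above the critical mean curvature}

By Corollary~\ref{coro:criterion}, the sets $\{F\ge c\}$ and $\{F\le-c\}$ are
barriers away from the axes when $c$ and then $\eps$ are small. They are not
barriers near the axes, where $e^zg''$ is unbounded. We first repair this
defect and then deduce the main results.

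\subsection{Hiding the axes}

\begin{prop}\label{prop:composite}
There are disjoint closed $\Lambda$-invariant sets $B_\pm\subset\Sol$, with
nonempty interiors, which have the following property. For each sufficiently
small $\eps$, there is $h_0>0$ such that both are $h_0$-barriers in
$X_{\kappa,\eps}$.
\end{prop}

The set $B_+$ is the union of $\{F\ge c\}$ and of one further piece for each
positive interval along each axis. These pieces cover the part of $\{F=c\}$
which has the wrong curvature, and their own edges lie inside $\{F>c\}$. This is
the same kind of arrangement as the catenoid and tall rectangles in the
butterfly barrier of \cite{KM}.

\begin{proof}
We construct $B_+\subset\{F>0\}$. The same construction for $-F$, with $x$
replaced by $-x$ in the tubes, gives $B_-\subset\{F<0\}$.

\smallskip
\emph{Choice of constants.}
Work in the coordinates of Section~\ref{sec:axes} around an axis, and put
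$s=\vartheta/32$. For each positive interval $I$, let $\psi_I=\varphi_{I'}$,
where $I'$ is the interval concentric with $I$ of length $(1-2s)|I|$. The
difference $\varphi_I-\psi_I$ increases with the distance from the midpoint,
from the value $s|I|/2$ to the value $s|I|$, which it takes outside $I$. Also
$g\ge\varphi_I$ on $\RR$, since $g$ is $1$-Lipschitz and vanishes at the ends
of $I$. Thus
\begin{equation}\label{eq:gap1}
g-\psi_I\ge s|I|/2\ \text{ on }\RR,\qquad g-\psi_I\le s|I|\ \text{ on }I.
\end{equation}
By \eqref{eq:basic}, $I\subset[-2|I|,2|I|]$, and so
$|\psi_I(y)+|y||\le3|I|$. Together with \eqref{eq:beta}, this gives
$g-\psi_I\ge\beta|y|-3|I|$. Taking a convex combination with
\eqref{eq:gap1}, we find $\gamma>0$, depending only on $s$ and $\beta$, such
that
\begin{equation}\label{eq:gap2}
\gamma(|y|+|I|)\le g(y)-\psi_I(y)\le3(|y|+|I|)\qquad\text{for all }y\in\RR.
\end{equation}
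Let $C_0$ bound the ratio of the lengths of consecutive positive intervals on a
half-line, for all axes, and set
\[
K=\max\Big(\frac2\gamma,\frac2\beta,\frac1s\Big),\qquad
\theta=\frac1{12(1+C_0)},\qquad \alpha=\frac\theta{16},\qquad
\omega=\frac{\vartheta\alpha}{10K}.
\]
Finally, let $c>0$ be so small that $Kc<\delta$ and, using \eqref{eq:error},
\begin{equation}\label{eq:error2}
|F-\xi-e^{-z}g(y)|\le\omega c/2\qquad\text{on }N(Kc).
\end{equation}
We will decrease $c$ twice more below.

\smallskip
\emph{The pieces.}
For each positive interval $I$, define
\[
G_I=e^z\Big(x-\frac{\alpha c^2}{|I|}\Big)+e^{-z}\psi_I(y),\qquad
D_I=N(Kc)\cap\{G_I\ge\omega c\}.
\]
Each $G_I$ is a Scherk function. Let $B_+$ be the union of $\{F\ge c\}$ and of
the $D_I$, over all axes and all positive intervals. This set is
$\Lambda$-invariant, because the stabilizer of an axis permutes the functions
$G_I$. It is convenient to write
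\[
\rho_I=\frac{e^{-z}|I|}{c},\qquad
T_I=\frac{\alpha}{\rho_I}+\frac{e^{-z}(g(y)-\psi_I(y))}{c}.
\]
With this notation, \eqref{eq:error2} reads
\begin{equation}\label{eq:compare}
\Big|\frac{F-G_I}{c}-T_I\Big|\le\frac\omega2\qquad\text{on }N(Kc).
\end{equation}

Since $T_I>0$, we have $F>0$ on $D_I$, so $B_+\subset\{F>0\}$. On the other hand
$F\le|\xi|+|\eta|\le2Kc$ on $N(Kc)$. Thus $T_I\le2K$ on $D_I$, and
\eqref{eq:gap2} gives
\begin{equation}\label{eq:rho}
\frac{\alpha}{2K}\le\rho_I\le\frac{2K}{\gamma}\qquad\text{on }D_I.
\end{equation}
In particular, the $D_I$ form a locally finite family, and $B_+$ is closed.

We claim next that
\begin{equation}\label{eq:hidden}
D_I\cap\del N(Kc)\subset\{F>c\}.
\end{equation}
On the faces $|\eta|=Kc$, we have $T_I\ge\gamma K\ge2$ by \eqref{eq:gap2}, so
$F>c$ at points of $D_I$. On the faces $\xi=\pm Kc$, \eqref{eq:beta} and
\eqref{eq:error2} give
\begin{equation}\label{eq:faces}
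\pm F\ge\beta Kc-\omega c/2>c .
\end{equation}
So $F>c$ on one of these faces, and the other does not meet $D_I$. This proves
\eqref{eq:hidden}.

It remains to examine each point $p\in\del B_+$. We shall find a Scherk function
near $p$ whose superlevel set through $p$ lies in $B_+$, and which satisfies
\eqref{eq:criterion} near $p$, with $t=\omega c/2$ and with $C_1$ independent of
$p$. The proposition then follows from Corollary~\ref{coro:criterion}. Note that
$F(p)\le c$, with equality if $p$ lies in none of the $D_I$.

\smallskip
\emph{Case 1: $p\in D_I$ for some $I$.}
By \eqref{eq:hidden}, $p$ is interior to $N(Kc)$. Hence $G_I(p)=\omega c$, and
$\{G_I\ge\omega c\}\subset B_+$ near $p$. For $G_I$ we have $u=0$, and by
\eqref{eq:rho}, near $p$,
\[
|v|\le\frac{2e^z}{(1-2s)|I|}\le\frac{3}{c\,\rho_I(p)}\le\frac{6K}{\alpha c}.
\]
Since $6K\omega/\alpha<\vartheta$, this gives $|v|G_I\le\vartheta$ near $p$.
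Moreover $\del_zG_I=G_I-2e^{-z}\psi_I$ is uniformly bounded, since
$e^{-z}|\psi_I|\le|\eta|+3c\rho_I$. So \eqref{eq:criterion} holds.

\smallskip
\emph{Case 2: $F(p)=c$, and $p$ is not interior to any tube $N(\delta)$.}
The part of $S$ outside the open tubes is compact modulo $\Lambda$. It has an
invariant neighborhood on which $F$ is a Scherk function and $u$, $v$, $F_z$ are
bounded. If $c$ is small enough, then by compactness this neighborhood contains
all such $p$, and \eqref{eq:criterion} holds for $F$ near them.

\smallskip
\emph{Case 3: $F(p)=c$, and $p$ is interior to a tube $N(\delta)$ but lies in
none of the $D_I$.}
We claim that at $p$,
\begin{equation}\label{eq:claim}
|\eta|\ge\theta c,\qquad\text{and}\qquad
\rho_I\ge\frac1{2s}\ \text{ if $y$ lies in a positive interval $I$}.
\end{equation}
If $|\eta|\ge Kc$, both are clear, since $\rho_I\ge|\eta|/(2c)$ for $y\in I$ by
\eqref{eq:basic}. Suppose then that $|\eta|<Kc$. As $F$ increases with $x$,
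\eqref{eq:faces} shows that $p\in N(Kc)$. Therefore $G_I(p)<\omega c$ for every
positive $I$, and \eqref{eq:compare} gives
\begin{equation}\label{eq:T}
T_I(p)>1-\frac{3\omega}2\ge\frac34\qquad\text{for every positive $I$}.
\end{equation}
If we had $|\eta|<\theta c$, we could choose a positive $I$ with
$\theta\le\rho_I(p)\le C_0\theta$. By \eqref{eq:gap2}, we would then get
\[
T_I(p)\le\frac\alpha\theta+3(\theta+C_0\theta)=\frac1{16}+\frac14,
\]
contrary to \eqref{eq:T}. So $|\eta|\ge\theta c$. If $y$ lies in a positive
interval $I$, it follows that $\rho_I\ge\theta/2$, and \eqref{eq:gap1} gives
$T_I(p)\le\frac18+s\rho_I$. Now \eqref{eq:T} yields $s\rho_I>\frac12$, which
proves \eqref{eq:claim}.

It follows that $p$ is not exceptional. Indeed, $y\neq0$, and $F<0$ at the
exceptional points over negative intervals. At an exceptional point over a
positive interval $I$ with $\rho_I\ge1/(2s)$, we have
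\[
F\ge e^{-z}g\ge\frac3{16}c\rho_I\ge\frac{3c}{32s}>c .
\]
Thus $F$ is a Scherk function near $p$. There we have $|F_z|\le2\delta$ and
$|u|=2e^{-z}m_\pm\le C\delta$, so that $|u|F\le\vartheta/2$ if $c$ is small.
Over a basic interval $I$,
\[
|v|=\frac{2e^z}{|I|}\le\frac4{|\eta|},
\]
which is uniformly bounded by \eqref{eq:claim}. Over negative intervals $v>0$.
If $y(p)$ lies in a positive interval $I$, then over this interval
$vF=-2F/(c\rho_I)$, whose value at $p$ is at least $-4s=-\vartheta/8$. Hence
$vF\ge-\vartheta/2$ almost everywhere near $p$, and \eqref{eq:criterion} holds
in this case too.
\end{proof}

\subsection{Triply periodic stable surfaces}

\begin{theo}\label{theo:main}
Let $X$ be $\Sol$ with any left invariant metric, and let $\Lambda_0$ be any
lattice in $\Sol$. There exist a finite index subgroup
$\Lambda'\subset\Lambda_0$ and a number $H_0>0$ such that, for every
$H\in(0,H_0)$, the manifold $\Lambda'\backslash X$ contains a closed, connected,
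embedded, stable $H$-surface.

Each component of its preimage in $X$ is a complete, properly embedded, stable
$H$-surface which is invariant under a lattice and has bounded second
fundamental form.
\end{theo}

\begin{proof}
We may assume that $X=X_{\kappa,1}$. Let $\Lambda$ and $B_\pm$ be as in
Proposition~\ref{prop:composite}, and choose an integer $\ell$ so large that
this proposition applies with $\eps=\ell^{-2}$. The sets $B_\pm$ descend to
disjoint $h_0$-barriers in the closed manifold
$\Lambda\backslash X_{\kappa,\eps}$. By Proposition~\ref{prop:barriers}, this
manifold contains a closed embedded stable $H$-surface for every
$H\in(0,h_0/2)$, and we keep one of its components.

The automorphism $\delta_\ell$ induces an isometry from
$\Lambda\backslash X_{\kappa,\eps}$ to $\Lambda'\backslash X$, where
$\Lambda'=\delta_\ell(\Lambda)$. The group $\Lambda'$ has index at most $2$ in
the group generated by $\ell\calP$ and $(0,0,\tau)$, so it is a finite index
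subgroup of $\Lambda_0$. This proves the first assertion.

Each component of the preimage in $X$ is properly embedded and covers a closed
stable surface. It is therefore complete and stable, and has bounded second
fundamental form. Its stabilizer has finite index in $\Lambda'$ by
Proposition~\ref{prop:periods}.
\end{proof}

We recall two facts about the critical mean curvature. If $X$ is diffeomorphic
to $\RR^3$, then $2H(X)$ is the Cheeger constant of $X$ \cite{MMPR}. If $X$ is a
semidirect product $\RR^2\rtimes\RR$ and $E_3$ is a unit vector orthogonal to
$\RR^2$, this Cheeger constant is $|\mathrm{tr}\,\mathrm{ad}\,E_3|$, see
\cite{PS,MP}. Thus $H(X)=0$ for every left invariant metric on $\Sol$.

\begin{coro}
The Stability Conjecture \eqref{eq:conj} is false for every left invariant
metric on $\Sol$. It remains false if the supremum is taken only over properly
embedded surfaces of bounded curvature.
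\end{coro}

\subsection{Non-unimodular groups}

For $r>0$, let $X^r_\kappa$ be $\RR^3$ with the product
\[
(w,z)\cdot(w',z')=(w+M_r(z)w',\,z+z'),\qquad
M_r(z)=\mathrm{diag}(e^{-rz},e^z),
\]
where $w=(x,y)$. We give it the left invariant metric \eqref{eq:metric}, with
$\eps=1$ and with $E_1$ replaced by $e^{-rz}\del_x$. Then
$X^1_\kappa=X_{\kappa,1}$, and $H(X^r_\kappa)=|r-1|/2$. When $r\ne1$ this group
has no lattices, but a single equivariant surface can still be deformed into
it.

\begin{theo}\label{theo:nonunimodular}
For each $\kappa\in(-1,1)$ there is $H>0$ such that $X^r_\kappa$ contains a
complete immersed stable $H$-surface for all $r$ sufficiently close to $1$. In
particular, \eqref{eq:conj} fails in $X_\kappa^r$ for all $r$ close to $1$.
\end{theo}

\begin{proof}
We first show that some surface $\Sigma$ provided by Theorem~\ref{theo:main} is
strictly stable, meaning that the first eigenvalue of its Jacobi operator is
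positive. Suppose that a closed connected embedded stable $H$-surface in
$\Lambda'\backslash X$ is not strictly stable. The kernel of its Jacobi operator
is spanned by a positive function, so the constants are complementary to the
image. By the implicit function theorem, the nearby surfaces of constant mean
curvature form a smooth curve. Along this curve, every surface which is stable
but not strictly stable is a critical point of $H$, as one sees by pairing the
linearized equation with its positive Jacobi function. The space of closed
embedded surfaces is second countable, so countably many such curves contain
all these surfaces. By Sard's theorem, their mean curvatures form a null set. We
choose $H\in(0,H_0)$ outside this set.

Let $\pi=\pi_1(\Sigma)$, let $\varrho:\pi\to\Sol$ be the holonomy, and let
$\iota=(w,z):\tilde\Sigma\to X$ be the corresponding equivariant immersion. The
surface $\Sigma$ is orientable, and $\pi$ has a standard presentation whose one
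relation is a product of commutators. In $X^r_\kappa$,
\[
[(w_1,z_1),(w_2,z_2)]=\big((\mathrm{Id}-M_r(z_2))w_1+(M_r(z_1)-\mathrm{Id})w_2,\ 0\big).
\]
If we keep the $z$-coordinates of the images of the generators fixed, the
relation becomes a linear equation for their $w$-coordinates, with values in
$\RR^2$ and depending smoothly on $r$. By Proposition~\ref{prop:periods}, one of
these $z$-coordinates is nonzero, so this linear map is surjective. Its kernel
thus varies smoothly, and $\varrho$ extends to a smooth family of homomorphisms
$\varrho_r:\pi\to X^r_\kappa$ with the same $z$-coordinate.

Choose $\chi\in C^\infty_c(\tilde\Sigma)$ whose translates by $\pi$ sum to $1$.
Since $\varrho_r(\sigma)$ acts affinely on the coordinate $w$, we can define
\[
w_r(p)=\sum_{\sigma\in\pi}\chi(\sigma^{-1}p)\;\varrho_r(\sigma)\big(w(\sigma^{-1}p)\big).
\]
The map $\iota_r=(w_r,z)$ is $\varrho_r$-equivariant, depends smoothly on $r$,
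and equals $\iota$ for $r=1$. For $r$ near $1$ it is an immersion into
$X^r_\kappa$. The mean curvature of the normal graph over $\iota_r$ of a small
function $\zeta\in C^{2,1/2}(\Sigma)$ descends to $\Sigma$ and depends smoothly
on $(r,\zeta)$. Its derivative in $\zeta$ at $(1,0)$ is a multiple of the Jacobi
operator of $\Sigma$, which is invertible. The implicit function theorem
therefore gives a $\varrho_r$-equivariant $H$-surface for each $r$ near $1$. Its
induced metric and Jacobi operator descend to $\Sigma$, where the first
eigenvalue remains positive. Hence it is complete and stable. Finally,
$H>|r-1|/2$ for $r$ close to $1$.
\end{proof}

\section{Open questions}

We end with some problems which these examples suggest.

\subsection{Stable surfaces in $\Sol$}

Our proof gives no useful lower bound for $H_0$. For the standard metric, the
supremum in \eqref{eq:conj} is now known to lie in $(0,1/\sqrt3\,]$.

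\begin{prob}
Determine the largest mean curvature of a complete stable $H$-surface in the
standard $\Sol$. Is it the same for embedded and for immersed surfaces?
\end{prob}

\subsection{Other homogeneous spaces}

Theorem~\ref{theo:nonunimodular} is perturbative, and the surfaces it provides
are only known to be immersed.

\begin{prob}
Does \eqref{eq:conj} fail in $X^r_\kappa$ for every $r>0$? Does it fail for some
left invariant metric on the universal cover of $\mathrm{SL}(2,\RR)$?
\end{prob}

Our results do not decide the conjecture in $\HxR$ or $\Nil$. In those spaces
the vertical Killing field commutes with the identity component of the isometry
group, so no twisting of the periods can remove the Jacobi function which it
induces.

\begin{prob}
Does \eqref{eq:conj} hold in every homogeneous three-manifold which is
diffeomorphic to $\RR^3$ and has a four-dimensional isometry group?
\end{prob}

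\begin{thebibliography}{99}

\bibitem{FCS}
D.~Fischer-Colbrie and R.~Schoen, \emph{The structure of complete stable minimal
surfaces in $3$-manifolds of non-negative scalar curvature}, Comm. Pure Appl.
Math. \textbf{33} (1980), 199--211.

\bibitem{FH}
W.~Floyd and A.~Hatcher, \emph{Incompressible surfaces in punctured-torus
bundles}, Topology Appl. \textbf{13} (1982), 263--282.

\bibitem{Fried}
D.~Fried, \emph{Transitive Anosov flows and pseudo-Anosov maps}, Topology
\textbf{22} (1983), 299--303.

\bibitem{KM}
B.~R. Kloeckner and R.~Mazzeo, \emph{On the asymptotic behavior of minimal
surfaces in $\HxR$}, Indiana Univ. Math. J. \textbf{66} (2017), 631--658;
arXiv:1506.02838.

\bibitem{Manzano}
J.~M. Manzano, \emph{Total curvature and area growth of entire minimal graphs in
Heisenberg space}, arXiv:2611.31046.

\bibitem{MPR}
J.~M. Manzano, J.~P\'erez and M.~M. Rodr\'{\i}guez, \emph{Parabolic stable
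surfaces with constant mean curvature}, Calc. Var. Partial Differential
Equations \textbf{42} (2011), 137--152.

\bibitem{MMPR}
W.~H. Meeks III, P.~Mira, J.~P\'erez and A.~Ros, \emph{Isoperimetric domains of
large volume in homogeneous three-manifolds}, Adv. Math. \textbf{264} (2014),
546--592.

\bibitem{MP}
W.~H. Meeks III and J.~P\'erez, \emph{Constant mean curvature surfaces in metric
Lie groups}, Contemp. Math. \textbf{570}, Amer. Math. Soc., 2012, 25--110.

\bibitem{Menezes}
A.~Menezes, \emph{Periodic minimal surfaces in semidirect products}, J. Aust.
Math. Soc. \textbf{96} (2014), 127--144.

\bibitem{Morgan}
F.~Morgan, \emph{Regularity of isoperimetric hypersurfaces in Riemannian
manifolds}, Trans. Amer. Math. Soc. \textbf{355} (2003), 5041--5052.

\bibitem{NR}
B.~Nelli and H.~Rosenberg, \emph{Global properties of constant mean curvature
surfaces in $\HxR$}, Pacific J. Math. \textbf{226} (2006), 137--152.

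\bibitem{Nguyen}
M.~H. Nguyen, \emph{The Dirichlet problem for the minimal surface equation in
$\Sol$, with possible infinite boundary data}, Illinois J. Math. \textbf{58}
(2014), 891--937.

\bibitem{PS}
N.~Peyerimhoff and E.~Samiou, \emph{The Cheeger constant of simply connected,
solvable Lie groups}, Proc. Amer. Math. Soc. \textbf{132} (2004), 1525--1529.

\bibitem{Rosenberg}
H.~Rosenberg, \emph{Constant mean curvature surfaces in homogeneously regular
$3$-manifolds}, Bull. Austral. Math. Soc. \textbf{74} (2006), 227--238.

\bibitem{Scott}
P.~Scott, \emph{The geometries of $3$-manifolds}, Bull. London Math. Soc.
\textbf{15} (1983), 401--487.

\bibitem{ZZ}
X.~Zhou and J.~J. Zhu, \emph{Min-max theory for constant mean curvature
hypersurfaces}, Invent. Math. \textbf{218} (2019), 441--490.

\end{thebibliography}

\end{document}
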